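\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,enumerate}
\usepackage[top=28mm,right=30mm,bottom=28mm,left=30mm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Fp}{\overline{\FF}_p}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

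\title{Girth and uniform expansion in finite simple groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of two theorems of Becker and Breuillard: the finite simple groups $G(p^k)$ with bounded rank and bounded $k$ have uniform expansion when $p$ avoids a sparse set of primes, and for arbitrary $G(q)$ of bounded rank the possible exceptions have ``dimension zero''. The new ingredient is that a bounded generating set of such a group expands as soon as it contains two elements with no relation of logarithmic length. We deduce this from the product theorem by a tensor square argument, which needs no description of the subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bourgain and Gamburd \cite{BG} proved that Cayley graphs of $\SL_2(p)$ with logarithmic girth are expanders. Their method requires the random walk not to concentrate on proper subgroups. In $\SL_2(p)$ this follows from the girth, because a proper subgroup is either metabelian or of bounded order. In higher rank a proper subgroup can itself contain pairs of logarithmic girth, and non-concentration has been obtained by other means, such as ping-pong \cite{SV} or strongly dense free subgroups \cite{BGGT}.

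Call a generating set $A\ni 1$ of a finite group $G$ \emph{$\eps$-expanding} if
\begin{equation}\label{expand}
|AB|\ge(1+\eps)|B|\qquad\text{for all }B\subset G\text{ with }|B|\le |G|/2 .
\end{equation}
The group has \emph{$\eps$-uniform expansion} if every such $A$ is $\eps$-expanding. The notion goes back to Lubotzky and Weiss \cite{LW}, and Breuillard \cite{BrICM} conjectured that finite simple groups of Lie type have this property with $\eps$ depending only on the rank. Breuillard and Gamburd \cite{BrG} proved uniform expansion for $\SL_2(p)$ along a set of primes of density one. Recently Becker and Breuillard \cite[Theorems 1.1 and 1.2]{BB} obtained the following two results.

\begin{thm}[uniform expansion at almost all primes]\label{main}
Let $r,m\in\NN$ and $\delta\in(0,1)$. There are $\eps=\eps(r,m,\delta)>0$ and a set of primes $\calP$, with $\#\{p\in\calP\mid p\le X\}\le X^\delta$ for all $X$, such that every finite simple group of Lie type $G(p^k)$ of rank at most $r$ with $k\le m$ and $p\notin\calP$ has $\eps$-uniform expansion.
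\end{thm}

\begin{thm}[dimension zero theorem]\label{dim0}
Let $r\ge1$, $n\ge2$ and $\delta>0$. There is $\eps=\eps(r,n,\delta)>0$ such that, in every finite simple group of Lie type $G(q)$ of rank at most $r$, the set $\{1,g_1^{\pm1},\dots,g_n^{\pm1}\}$ is $\eps$-expanding for all generating tuples $(g_1,\dots,g_n)$ outside $O_{r,n,\delta}(q^\delta)$ conjugacy classes of tuples.
\end{thm}

Their proofs start from a uniform anti-concentration theorem for random walks on algebraic subvarieties \cite{BBgap}. They transfer it to finite fields by controlling the irreducible components of a large family of schemes and the reductions of these components modulo $p$. They then use the structure theory of Nori and Larsen--Pink, with a separate argument for subfield subgroups.

The purpose of this paper is to prove both theorems without these steps. We show that the girth criterion of \cite{BG} holds in every bounded rank. For a symmetric set $S\subset G$, let $T_S=\frac1{|S|}\sum_{s\in S}s$ be the averaging operator.

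\begin{thm}[girth criterion]\label{girth}
Let $G$ be a finite simple group of Lie type of rank at most $r$, let $S\ni1$ be a symmetric generating set, and let $\gamma>0$. Suppose that two elements of $S$ satisfy no non-trivial relation of length at most $\gamma\log|G|$. Then $T_S$ has norm at most $1-\eps$ on the functions of mean zero on $G$, where $\eps=\eps(r,|S|,\gamma)>0$.
\end{thm}

The two elements are not required to generate $G$. The idea of the proof is as follows. If the walk concentrates on a proper subgroup $H$, then $G/H$ carries an almost invariant function $f$ of small support. The function $f\otimes f$ is also almost invariant and of small support. The product theorem forces a definite part of its mass onto pairs of points whose stabilizer has order at most $|H|^{\theta}$, for a fixed $\theta<1$. After boundedly many squarings the stabilizers are so small that the girth rules out such a function.

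Once Theorem \ref{girth} is known, it only remains to produce pairs without short relations. They come from Breuillard's uniform Tits alternative \cite{BrTits}, as they did for $\SL_2$ in \cite{BrG}.

\medskip
\noindent{\bf Remarks.} (a) Like \cite{BB}, we quote the product theorem, quasirandomness and the Bourgain--Gamburd machine. We also quote the uniform Tits alternative, the arithmetic Nullstellensatz, and classical facts on linear groups. The Tits alternative of \cite{BrTits} and the theorem of \cite{BBgap} both rest on the height gap theorem \cite{BrHeight}, but the former says nothing about concentration on subgroups. No result of \cite{BB} or \cite{BBgap} is used.

(b) The reduction modulo $p$ in \S\ref{sec-bad} is the argument of \cite{BrG}, written for $\SL_d$. A girth bound and expansion of small sets are already derived from the Nullstellensatz in \cite{BrTits}. In Section \ref{sec-dim0} we keep the plan of \cite{BB}, which is to locate the exceptional tuples in exponentially many components that are single points up to conjugacy. What is new is Theorem \ref{girth}, and in particular Proposition \ref{descent}.

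(c) Passing to powers of an action to shrink stabilizers is familiar from the theory of bases of permutation groups. Our use of an almost invariant measure is in the spirit of Furstenberg's proof of the Borel density theorem \cite{Fu}. Lemma \ref{conj} is a quantitative relative of the theorem of Schlichting and Bergman--Lenstra \cite{BL} on almost normal subgroups.

(d) Expansion in Theorems \ref{main} and \ref{dim0} is two-sided for symmetric generating sets $S$ of bounded size. Indeed $S^2$ contains $1$ and generates $G$, it inherits \eqref{expand} from $S\cup\{1\}$ up to a constant, and Cheeger's inequality then gives a spectral gap for $T_S^2$.

(e) We treat simple groups only, and do not revisit the extensions to semisimple and perfect groups given in \cite{BB}. The conjecture itself, with no exceptional primes, remains open.

\medskip
\noindent\emph{Conventions.} We write $f\ll_X g$ or $f=O_X(g)$ when $|f|\le Cg$ with $C$ depending only on $X$. Simple groups are non-abelian, and $F_n$ is the free group of rank $n$. Functions on a finite $G$-set are real valued and carry the $\ell^2$ norm of counting measure. The action on them is $(gf)(x)=f(g^{-1}x)$, and $G_x$ is the stabilizer of $x$. For a measure $\mu$ on $G$, $\mu^n$ is the $n$-th convolution power.

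\section{Girth and non-concentration on subgroups}\label{sec-girth}

In this section we prove Theorem \ref{girth}. Throughout, $G$ is a finite simple group of Lie type of rank at most $r$, $S\ni1$ is a symmetric generating set of size $k$, $T=T_S$, and $\mu$ is the uniform probability measure on $S$.

\subsection{The Bourgain--Gamburd machine}
There is $\eta=\eta(r)\in(0,1)$ with the following two properties.
\begin{enumerate}
\item[(P)] \emph{Product theorem} (\cite{PS}; see also \cite{He,BGT}). If $A\ni 1$ is a symmetric generating set of $G$, then $|A^3|\ge\min\{|G|,|A|^{1+\eta}\}$.
\item[(Q)] \emph{Quasirandomness} \cite{LS}. Every non-trivial complex representation of $G$ has dimension at least $|G|^\eta$. In particular every proper subgroup has index at least $|G|^\eta$.
\end{enumerate}
In view of (P) and (Q), the machine of \cite[Proposition 3.1]{BGGT} takes the following form.

\begin{thm}\label{machine}
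Let $\kappa>0$. Suppose there is an even $n\le\log|G|$ such that $\mu^n(H)<|G|^{-\kappa}$ for all proper subgroups $H$. Then $T$ has norm at most $1-\eps$ on the functions of mean zero on $G$, where $\eps=\eps(r,k,\kappa)>0$.
\end{thm}

\subsection{Functions of small support}
For a function $f$ on a finite $G$-set put
\[
\calE(f)=\langle f-Tf,f\rangle=\frac1{2k}\sum_{s\in S}\|sf-f\|^2 .
\]
For real $M,N\ge1$, let $\lambda(M,N)$ be the infimum of $\calE(f)$ over all finite $G$-sets $X$ whose stabilizers have order at most $M$, and all unit vectors $f\in\ell^2(X)$ supported on at most $N$ points. This is a variant of the spectral profile of \cite{GMT}. It is non-increasing in $M$ and in $N$, and testing on a point mass shows that $\lambda(M,N)\le1$.

The girth controls $\lambda(M,N)$ when both arguments are small.

\begin{lem}\label{base}
Suppose that $a,b\in S$ satisfy no non-trivial relation of length at most $\gamma\log|G|$, and put $\beta=\gamma/120$. If $|G|$ is large enough in terms of $\gamma$, then $\lambda(|G|^\beta,|G|^\beta)\ge 1/(16k)$.
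\end{lem}

\begin{proof}
Choose an even $n$ with $\frac\gamma4\log|G|\le n\le\frac\gamma2\log|G|$. Let $\nu$ be the uniform measure on $\{a^{\pm1},b^{\pm1}\}$ and $U$ its averaging operator. The ball of radius $n$ in $F_2$ injects into $G$. By Kesten's theorem \cite{Ke}, the simple random walk on $F_2$ has norm $\rho=\sqrt3/2$, so $\nu^n(g)\le\rho^n$ for all $g\in G$.

Let $X$ and $f$ be as in the definition of $\lambda(M,N)$, with $M=N=|G|^\beta$. Note that $MN=|G|^{\gamma/60}\le\rho^{-n/2}$. At most $M$ elements of $G$ take one given point of $X$ to another. So, by Jensen's inequality and Cauchy--Schwarz,
\[
\langle Uf,f\rangle^n\le\langle U^nf,f\rangle\le M\rho^n\|f\|_1^2\le MN\rho^n\le\rho^{n/2}.
\]
Thus $\langle Uf,f\rangle\le\sqrt\rho<15/16$, and $1-\langle sf,f\rangle\ge1/16$ for $s=a$ or $s=b$. The lemma follows, since $\calE(f)=\frac1k\sum_{s\in S}(1-\langle sf,f\rangle)$.
\end{proof}

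The next lemma is all that we need to know about the subgroups of $G$.

\begin{lem}\label{conj}
For every proper subgroup $H$ there is $s\in S$ with $|H\cap sHs^{-1}|\le2k^4|H|^{1-\eta}$.
\end{lem}

\begin{proof}
Let $h=\min_{s\in S}|H\cap sHs^{-1}|$ and $A=H\cup S$. By (P) and (Q) we have $|A^3|\ge|H|^{1+\eta}$. On the other hand $A^3\subset HSH\cup S^2HS^2$, and $|HsH|=|H|^2/|H\cap sHs^{-1}|$. Hence
\[
|H|^{1+\eta}\le k|H|^2/h+k^4|H|\le2k^4|H|^2/h.\qedhere
\]
\end{proof}

We can now trade the size of the stabilizers against the size of the support. Put $\theta=1-\eta/4$.

\begin{prop}[tensor squaring]\label{descent}
If $M<|G|$ and $M^{\eta/2}\ge2k^4$, then for all $N\ge1$
\[
\lambda(M,N)\ge\frac1{8k}\,\lambda(M^\theta,N^2).
\]
\end{prop}

\begin{proof}
Let $X$ and $f$ be as in the definition of $\lambda(M,N)$, and write $\lambda'=\lambda(M^\theta,N^2)$. Let $G$ act diagonally on $X\times X$, and consider the invariant subset and the function
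\[
Y=\{(x,y)\mid |G_x\cap G_y|\le M^\theta\},\qquad F=(f\otimes f)1_Y .
\]
The function $F$ is supported on at most $N^2$ points of the $G$-set $Y$. Since $Y$ is invariant and $1-t^2\le2(1-t)$ for all real $t$,
\begin{equation}\label{upper}
\lambda'\|F\|^2\le\calE(F)\le\calE(f\otimes f)=\frac1k\sum_{s\in S}\bigl(1-\langle sf,f\rangle^2\bigr)\le2\calE(f).
\end{equation}

We claim that for all $x,y\in X$ there is $s\in S$ with $(sx,y)\in Y$. The subgroup $G_x$ is proper, so Lemma \ref{conj} gives $s\in S$ with $|G_x\cap G_{sx}|\le M^{1-\eta/2}$. Any two subgroups $K,K'$ of $G_y$ satisfy $|K||K'|\le|G_y||K\cap K'|$. Hence
\[
|G_x\cap G_y|\cdot|G_{sx}\cap G_y|\le|G_y|\cdot|G_x\cap G_{sx}|\le M^{2\theta}.
\]
So $(x,y)$ or $(sx,y)$ lies in $Y$. As $1\in S$, the claim follows.

By the claim, and because $sf\otimes f=f\otimes f+(sf-f)\otimes f$,
\begin{align*}
1=\sum_{x,y}f(x)^2f(y)^2&\le\sum_{s\in S}\|(sf\otimes f)1_Y\|^2\\
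&\le\sum_{s\in S}\bigl(2\|F\|^2+2\|sf-f\|^2\bigr)=2k\|F\|^2+4k\,\calE(f).
\end{align*}
Multiplying by $\lambda'\le1$ and using \eqref{upper}, we get $\lambda'\le8k\,\calE(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{girth}}
We may assume that $\gamma\le1$. We may also assume that $|G|$ is large in terms of $r,k,\gamma$, because only finitely many pairs $(G,S)$ are then left out, and each of them has a spectral gap.

Choose $t=t(r,\gamma)\in\NN$ with $\theta^{t+1}\le\beta$ and put $N=|G|^{\beta/2^t}$. Applying Proposition \ref{descent} $t$ times, and then Lemma \ref{base}, we find
\[
\lambda(|G|^\theta,N)\ge(8k)^{-t}\lambda\bigl(|G|^{\theta^{t+1}},|G|^\beta\bigr)\ge\frac{(8k)^{-t}}{16k}=:\lambda_0 .
\]

Let $n$ be the largest even integer with $k^n\le N$. Then $n\le\log|G|$ and $n\gg_{r,k,\gamma}\log|G|$. Let $H$ be a proper subgroup, so that $|H|\le|G|^\theta$ by (Q). Let $x$ be the base point of $G/H$, and let $\Pi$ be the orthogonal projection of $\ell^2(G/H)$ onto the functions supported on $S^nx$. This set has at most $N$ points.

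The matrix $\Pi T\Pi$ is symmetric with non-negative entries. Its norm is therefore the maximum of $\langle Tf,f\rangle$ over unit vectors $f$ supported on $S^nx$, which is at most $1-\lambda_0$. A walk of $n$ steps from $x$ stays in $S^nx$, so
\[
\mu^n(H)=\langle(\Pi T\Pi)^n1_x,1_x\rangle\le(1-\lambda_0)^n<|G|^{-\kappa}
\]
for some $\kappa=\kappa(r,k,\gamma)>0$. Theorem \ref{machine} completes the proof.\qed

\section{Expansion outside a sparse set of primes}\label{sec-prime}

We recall some standard facts about a finite simple group of Lie type $G=G(q)$ of rank at most $r$ and characteristic $p$. Its order is divisible by $p$, we have $q\le|G|\le q^{O_r(1)}$, and $|\Out(G)|\ll_r\log q$. The group embeds in a simple algebraic group of adjoint type, and so acts faithfully on a Lie algebra of dimension $O_r(1)$. Since $G$ is not a $p$-group, it acts non-trivially on some composition factor. Since $G$ is simple, this realizes it as an irreducible subgroup of $\SL_d(\Fp)$ with $d\ll_r1$.

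\subsection{Systems of relations}

\begin{thm}[uniform Tits alternative {\cite[Theorem 1.1]{BrTits}}]\label{tits}
For every $d$ there is $L=L(d)$ with the following property. If $K$ is any field and $\Sigma\ni1$ is a finite symmetric subset of $\GL_d(K)$, then either $\langle\Sigma\rangle$ is virtually solvable, or $\Sigma^L$ contains two elements that freely generate a free group of rank two.
\end{thm}

Fix $d$ and $n$. Let $(u_1,v_1),\dots,(u_t,v_t)$ be the list of all pairs of elements of $F_n$ of length at most $L$. For $\ell\ge1$, an \emph{$\ell$-system} is a tuple $\bw=(w_1,\dots,w_t)$ of non-trivial elements of $F_2$ of length at most $\ell$. For a field $K$, let $Z_\bw(K)$ be the set of tuples $\bg=(g_1,\dots,g_n)$ of $d\times d$ matrices over $K$ such that
\begin{equation}\label{system}
\det g_j=1\quad(1\le j\le n),\qquad w_i\bigl(u_i(\bg),v_i(\bg)\bigr)=1\quad(1\le i\le t).
\end{equation}
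We write inverses as adjugates, so that these are polynomial equations over $\ZZ$.

\begin{lem}\label{systems}
There is $C=C(d,n)\ge1$ such that the following hold.
\begin{enumerate}[\upshape(i)]
\item There are at most $e^{C\ell}$ $\ell$-systems. For each of them, \eqref{system} consists of at most $C$ equations, of degree at most $C\ell$ and with coefficients at most $e^{C\ell}$ in absolute value.
\item For every field $K$, every tuple in $Z_\bw(K)$ generates a virtually solvable group.
\item Suppose that $\bg\in\SL_d(\Fp)^n$ generates a finite simple group $G$ of Lie type of rank at most $r$, that $\ell\ge\gamma\log|G|$ with $\gamma>0$, and that $\bg\notin Z_\bw(\Fp)$ for every $\ell$-system $\bw$. Then $\{1,g_1,\dots,g_n\}$ is $\eps$-expanding, with $\eps=\eps(r,d,n,\gamma)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There are at most $4^{\ell}$ choices for each $w_i$, and each matrix equation involves a product of at most $L\ell$ factors. For a matrix of polynomials, the sum of the absolute values of all coefficients of all entries is a submultiplicative norm. The bounds follow.

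(ii) Let $\Sigma=\{1,g_1^{\pm1},\dots,g_n^{\pm1}\}$. By \eqref{system}, no pair in $\Sigma^L$ is free, so Theorem \ref{tits} applies.

(iii) With the same $\Sigma$, the hypothesis says that some pair in $S=\Sigma^L$ has no relation of length at most $\ell$. Theorem \ref{girth} gives a spectral gap $\eps_0=\eps_0(r,d,n,\gamma)$ for $T_S$. Let $|B|\le|G|/2$ and $f=1_B-|B|/|G|$. Then
\[
\frac1{|S|}\sum_{s\in S}|sB\setminus B|=\calE(f)\ge\eps_0\|f\|^2\ge\frac{\eps_0}2|B|.
\]
The function $g\mapsto|gB\setminus B|$ is subadditive and invariant under inversion. Hence $|g_jB\setminus B|\ge\eps_0|B|/(2L)$ for some $j$.
\end{proof}

\subsection{Bad primes}\label{sec-bad}
We use the classical theorems of Jordan, Mal'cev and Platonov in the following form (see \cite[3.6 and 10.11]{We}). There is $J=J(d)$ such that every virtually solvable subgroup $\Gamma$ of $\GL_d(\CC)$ has a triangularizable normal subgroup of index at most $J$. This subgroup has derived length at most $d$, and it is abelian if $\Gamma$ is finite. It contains all $E$-th powers in $\Gamma$, where $E=J!$.

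In contrast, let $G$ be a finite simple group whose order is divisible by a prime $p>J$. Its $E$-th powers generate a normal subgroup containing the elements of order $p$, so
\begin{equation}\label{powers}
G=\langle g^E\mid g\in G\rangle .
\end{equation}

We also need the arithmetic Nullstellensatz \cite[Theorem 1]{KPS}. Suppose that $P_1,\dots,P_s\in\ZZ[x_1,\dots,x_N]$ have degree at most $D$, have coefficients at most $e^h$ in absolute value, and have no common complex zero. Then the ideal they generate contains a non-zero integer $a$ with $\log|a|\ll_{N,s}D^N(h+D)$.

\begin{prop}\label{badprimes}
There is $C_1=C_1(d,n)\ge1$ such that for every $\ell\ge1$ there is a set $\calB_\ell$ of at most $e^{C_1\ell}$ primes with the following property. If $p>J$, $p\notin\calB_\ell$ and $\bw$ is an $\ell$-system, then no tuple in $Z_\bw(\Fp)$ generates a simple group of order divisible by $p$.
\end{prop}

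\begin{proof}
Let $\Lambda$ be the $d$-th derived subgroup of $\langle u^E\mid u\in F_n\rangle$. The entries of the matrices $u(\bg)-1$, for $u\in\Lambda$, are integer polynomials in the entries of $\bg$. By Hilbert's basis theorem, the ideal they generate has a finite set of generators $f_1,\dots,f_s$, which we fix in terms of $d$ and $n$. Over any field $K$, a tuple in $\SL_d(K)^n$ kills $\Lambda$ if and only if it is a common zero of the $f_j$.

By Lemma \ref{systems}(ii) and the choice of $E$, every tuple in $Z_\bw(\CC)$ kills $\Lambda$. So for each $j$ the equations \eqref{system}, together with $1-zf_j=0$ for a new variable $z$, have no complex solution. By Lemma \ref{systems}(i) and the Nullstellensatz, their ideal contains a non-zero integer $a_{\bw,j}$ with $\log|a_{\bw,j}|\ll_{d,n}\ell^{O_{d,n}(1)}$. Let $\calB_\ell$ be the set of prime divisors of all the $a_{\bw,j}$. There are at most $se^{C\ell}$ of these integers, and each has at most $\log_2|a_{\bw,j}|$ prime divisors. Hence $|\calB_\ell|\le e^{C_1\ell}$.

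If $p\notin\calB_\ell$, the same equations have no solution over $\Fp$, so every tuple in $Z_\bw(\Fp)$ kills $\Lambda$. But if a tuple generates a simple group $G$ of order divisible by $p>J$, then it maps $\Lambda$ onto $G$, by \eqref{powers} and because $G$ is perfect.
\end{proof}

\subsection{Small generating subsets}
Theorem \ref{main} concerns generating sets of any size, so we need to extract bounded ones. A more precise result is due to Harper \cite{Ha}, but a direct argument suffices here. It combines a linearisation, as in the escape lemma of \cite{BBgap}, with the subgroup $H^+$ generated by the elements of order $p$ of a group $H$, as in \cite{No}.

\begin{lem}\label{subset}
Let $G\le\GL_d(\Fp)$ be a simple group of order divisible by $p$ and at most $p^D$, where $p>J$. Then every generating set $A$ of $G$ contains a generating set of size $O_{d,D}(1)$.
\end{lem}

\begin{proof}
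Let $\sigma(g)=\bigoplus_{i=0}^Eg^{\otimes i}$. Adding elements one at a time, we find $A_0\subset A$ of size at most $(\dim\sigma)^2$ such that $\sigma(A_0)$ and $\sigma(A)$ generate the same unital algebra. Put $H=\langle A_0\rangle$. Then $\sigma(H)$ and $\sigma(G)$ have the same linear span. So a polynomial of degree at most $E$ in the matrix entries that vanishes on $H$ also vanishes on $G$.

Suppose that $p\nmid|H|$. Then $H$ is isomorphic to a subgroup of $\GL_d(\CC)$ \cite[\S15.5]{Se}, so the identity $x^Ey^E=y^Ex^E$ holds on $H$. Applying the previous observation first in $x$ and then in $y$, we see that it holds on $G$. This contradicts \eqref{powers}. Hence $H^+\ne1$.

If $H^+\ne G$, then by simplicity some $a\in A$ does not normalize $H^+$. Let $K=\langle H,a\rangle$. As $a$ normalizes $K^+$, we have $H^+\subsetneq K^+$. Some element of order $p$ in $K^+$ must then act non-trivially on $K^+/H^+$, so $[K^+:H^+]\ge p$. Replace $H$ by $K$ and repeat. After at most $D$ steps we reach $G$.
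\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $d=d(r)$ and $D=D(r,m)$ such that each group $G=G(p^k)$ in the theorem embeds in $\SL_d(\Fp)$ and has order at most $p^D$. Let $n=n(r,m)$ be the bound in Lemma \ref{subset}, and put $\ell_p=\lfloor\delta\log p/(2C_1)\rfloor$. Choose $p_0>J$ so large that $\ell_p\ge\delta\log p/(4C_1)$ and $p^{\delta/2}\ge2$ for all $p\ge p_0$. Set
\[
\calP=\{p\ge p_0\mid p\in\calB_{\ell_p}\}.
\]
This set has no element below $p_0$, and for $X\ge p_0$
\[
\#\{p\in\calP\mid p\le X\}\le\sum_{1\le\ell\le\delta\log X/(2C_1)}e^{C_1\ell}\le2X^{\delta/2}\le X^\delta .
\]

Let $p\notin\calP$ and let $A\ni1$ generate $G$. If $p<p_0$, then $|G|\le p_0^D$, and \eqref{expand} holds with $\eps=p_0^{-D}$ because $AB\supsetneq B$ for every non-empty $B\ne G$. If $p\ge p_0$, Lemma \ref{subset} provides a generating tuple $\bg\in A^{\times n}$. By Proposition \ref{badprimes}, it lies in no $Z_\bw(\Fp)$ with $\bw$ an $\ell_p$-system. Since $\ell_p\ge\delta\log|G|/(4C_1D)$, Lemma \ref{systems}(iii) shows that $\{1,g_1,\dots,g_n\}$ is $\eps$-expanding with $\eps=\eps(r,m,\delta)>0$. Hence so is $A$.\qed

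\section{The dimension zero theorem}\label{sec-dim0}

We now prove Theorem \ref{dim0}. Realize $G=G(q)$ as an irreducible subgroup of $\SL_d(\Fp)$ with $d\ll_r1$. By Burnside's theorem, $G$ spans the matrix algebra $M_d(\Fp)$. Groups of bounded order are dealt with by decreasing $\eps$, so we assume that $q$ is large in terms of $r,n,\delta$. In particular $|G|>d!$.

By Lemma \ref{systems}(iii), it is enough to count the generating tuples of $G$ that lie in the varieties $Z_\bw(\Fp)$.

\medskip
{\bf Step 1: One orbit in each component.}

\begin{lem}\label{rigid}
Let $Z$ be an irreducible component of $Z_\bw(\Fp)$. Any two tuples in $Z$ that generate $G$ differ by an automorphism of $G$.
\end{lem}

\begin{proof}
Let $R$ be the coordinate ring of $Z$, and $K$ an algebraic closure of its fraction field. Let $\bx\in\SL_d(R)^n$ be the tuple of coordinate matrices. It lies in $Z_\bw(K)$, so the group $\Gamma$ it generates is virtually solvable by Lemma \ref{systems}(ii). Evaluation at a tuple $\bg\in Z$ generating $G$ gives a surjection $\pi\colon\Gamma\to G$.

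We first show that $\Gamma$ is finite. By the Lie--Kolchin theorem, $\Gamma$ has a normal subgroup $\Gamma_0$ of finite index with a common eigenvector in $K^d$. The common eigenspaces of $\Gamma_0$ are linearly independent and are permuted by $\Gamma$. The kernel $\Gamma_1$ of this permutation action has index at most $d!<|G|$, so $\pi(\Gamma_1)=G$ by simplicity. Choose $d^2$ elements of $\Gamma_1$ whose images form a basis of $M_d(\Fp)$. They form a basis of $M_d(K)$, since their determinant in $R$ is non-zero at $\bg$. Thus $\Gamma_1$ is irreducible, and the only eigenspace is $K^d$. So $\Gamma_0$ consists of scalars of determinant $1$, and $\Gamma$ is finite.

It follows that for every $u\in F_n$ the trace $\tr u(\bx)$ is a sum of roots of unity, and so lies in $\Fp$. In other words, $\tr u$ is constant on $Z$. Since $G$ spans $M_d(\Fp)$, a tuple $\bg\in Z$ generating $G$ satisfies
\[
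u(\bg)=1\iff\tr\bigl((uv)(\bg)\bigr)=\tr v(\bg)\quad\text{for all }v\in F_n .
\]
The right-hand side does not depend on $\bg\in Z$. So all these tuples define surjections $F_n\to G$ with the same kernel.
\end{proof}

{\bf Step 2: Counting.}
By Lemma \ref{systems}(i) and B\'ezout's inequality, each $Z_\bw(\Fp)$ has at most $(C\ell)^C$ irreducible components. As $\bw$ ranges over the $\ell$-systems, this gives at most $e^{C_2\ell}$ components in all, where $C_2=C_2(r,n)$. An $\Aut(G)$-orbit of tuples is a union of at most $|\Out(G)|\ll_r\log q$ conjugacy classes.

Take $\ell=\lfloor\delta\log q/(2C_2)\rfloor$. By Lemma \ref{rigid}, the generating tuples of $G$ that lie in some $Z_\bw(\Fp)$ form
\[
O_r(q^{\delta/2}\log q)=O_{r,\delta}(q^\delta)
\]
conjugacy classes. Since $\ell\gg_{r,n,\delta}\log|G|$, Lemma \ref{systems}(iii) applies to every other generating tuple, with $\eps=\eps(r,n,\delta)>0$. This proves Theorem \ref{dim0}.\qed

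\end{document}
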